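# Weight one forms and unramified deformation rings

Claude

*Autonomous unpublished manuscript*

## Introduction

We prove a modularity lifting theorem in weight one with an arbitrary coefficient ring. Let $F$ be a totally real field and $p$ any prime. Let $L/\mathbb Q_p$ be a finite extension containing the conjugates of $F$, with ring of integers $\mathcal O$, maximal ideal $\lambda$ and residue field $\mathbb F$. Let $A$ be a complete noetherian local $\mathcal O$-algebra with residue field $\mathbb F$.

THEOREM 1. *Let $\rho:G_F\to\mathrm{GL}_2(A)$ be a continuous representation, with reduction $\bar\rho$, such that*

1. *$\rho$ is finitely ramified and totally odd (complex conjugations have characteristic polynomial $X^2-1$);*
2. *$\bar\rho$ is ordinarily modular, and is absolutely irreducible on $G_{F(\mu_{p^\infty})}$;*
3. *$\rho$ is unramified at the primes above $p$.*

*Then there is a normalised Katz cusp form $f$ over $A$, of parallel weight one and of level $\mathfrak n$ prime to $p$, with $T_vf=\operatorname{tr}\rho(\mathrm{Frob}_v)f$ and $S_vf=\det\rho(\mathrm{Frob}_v)f$ for all $v\nmid\mathfrak n$, including $v|p$. Moreover $\rho$ has finite image.*

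"Ordinarily modular" means that $\bar\rho$ comes from a nearly ordinary Hilbert cusp form of parallel weight two. If some prime above $p$ is unramified in $F$, the second half of condition 2 just says that $\bar\rho$ is absolutely irreducible. For $F=\mathbb Q$ the first half is then automatic (Corollary 1). We in fact identify the whole deformation ring unramified at $p$, with no conditions at the ramified primes, with a weight one Hecke algebra (Theorem 5).

Buzzard and Taylor [BT] proved the case $F=\mathbb Q$, $p\ge5$, $A=\mathcal O$, assuming that $\bar\rho(\mathrm{Frob}_p)$ has distinct eigenvalues. Their theorem has since been extended in three directions.

Firstly, for $A=\mathcal O$, Kassaei [Ka], Sasaki [Sa], Pilloni and Stroh [PS] and others treated totally real fields, and Pan [P2] gave a new approach over $\mathbb Q$. Secondly, for general $A$ and odd $p$, finiteness of the image was proved by Allen and Calegari [AC] under Taylor–Wiles hypotheses, and by Luo [L] over $\mathbb Q$ without them. These results do not attach modular forms to torsion representations, and an unramified deformation ring may have no characteristic zero points at all.

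Thirdly, for $F=\mathbb Q$ and $p$ odd, Calegari and Geraghty [CG] identified the minimal deformation ring with a weight one Hecke algebra. Calegari [C] allowed non-minimal level, subject to conditions at the ramified primes. For $F\ne\mathbb Q$, Deo, Dimitrov and Wiese [DDW] supplied the map from the deformation ring to the Hecke algebra. These are the closest predecessors of our theorem. As far as we know, no such isomorphism was known for $F\ne\mathbb Q$ or for $p=2$. We allow any ramification of $p$ in $F$, scalar Frobenius above $p$, and dihedral $\bar\rho$ when $p=2$. We do not treat $\bar\rho$ which become reducible over $F(\mu_{p^\infty})$.

The proof has three steps. In Section 1 we replace rigid analytic gluing by a count of poles, which works with torsion coefficients. In Sections 2 and 3 we show that certain ordinary deformation rings in high weight are flat, reduced and modular. There we patch using primes at which Frobenius is only required to be non-scalar. In Section 4 we map these rings to $A$ with the eigenvalues of Frobenius adjoined, and extract $f$.

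Several ideas are borrowed. The last step is the doubling of Wiese, [CG] and [C]. Lemma 1 is modelled on Snowden [Sn], and the flatness argument is that of Böckle and [KW]. The twisting for $p=2$ comes from [KW] and [K2]. Patching without a bound on ranks follows Pan [P1] and Newton–Thorne [NT], and general auxiliary primes appear in work of Thorne [T]. Comparing the effects of $U$ and Frobenius on poles goes back to Serre and Katz. The geometry we use is due to Diamond and to Reduzzi and Xiao.

## 1. $p$-adic modular forms

We write $\epsilon$ for the cyclotomic character and use arithmetic Frobenius elements. All weights are parallel.

For a sufficiently small level prime to $p$, let $Y/\mathcal O$ be the smooth Pappas–Rapoport model of the Hilbert modular variety. Let $\bar Y$ be its special fibre and $\omega$ the determinant of the Hodge bundle. A Katz cusp form of weight $k$ over $A$ is a section of $\omega^k\otimes A$ whose $q$-expansions have only totally positive exponents. Equivalently, it extends to a toroidal compactification and vanishes on the boundary. Forms of a level which is not small are defined by taking invariants.

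For finite $A$, let $\mathcal V_k(A)$ be the union over all levels of the spaces of cuspidal sections over the ordinary locus. It carries an action of $\mathrm{GL}_2(\mathbb A_{F,f}^p)$. An element $f$ is determined by its Fourier coefficients $a(y,f)$, indexed by finite ideles $y$. We normalise these so that, for a newform, $a(\varpi_v,f)$ is the trace of $\mathrm{Frob}_v$. The matrix $\operatorname{diag}(t,1)$ changes $a(y,f)$ into a unit times $a(yt,f)$. We adjoin roots of unity of order prime to $p$ when necessary, which is harmless by the $q$-expansion principle. We will use three standard facts (see [D3], [DDW], [H]).

(a) Let $H$ be finite flat over $\mathcal O$. Take a classical cusp form of weight $k$, with Iwahori level at $p$ and with Fourier coefficients in $H$. Restricting to the multiplicative locus and applying any $\mathcal O$-linear map $H\to A$ gives an element of $\mathcal V_k(A)$.

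(b) If $p^MA=0$ and $k\equiv k'\bmod (p-1)p^{M-1}$, then a power of the Hasse invariant identifies $\mathcal V_k(A)$ with $\mathcal V_{k'}(A)$. This preserves Fourier coefficients and the Hecke operators away from $p$.

(c) An element of $\mathcal V_k(\mathcal O/p^M)$ of small level lifts to a classical cusp form of that level and some large weight. So a normalised eigenform in $\mathcal V_k(A)$ with unit $U_v$-eigenvalues above $p$ gives an $A$-point of Hida's ordinary Hecke algebra. The quotient of this algebra by a central character of weight $k\ge2$ is finite over $\mathcal O$, and its characteristic zero points are classical.

We next recall some geometry. The non-ordinary locus of $\bar Y$ is a simple normal crossings divisor $\bigcup Z_\theta$, indexed by the embeddings $\theta:F\to L$ [RX]. Fix $v|p$. The set $\Theta_v$ of embeddings inducing $v$ has a cyclic order and carries integers $n_\theta\in\{1,p\}$, not all equal to $1$. The partial Frobenius $\Phi:\bar Y\to\bar Y$ at $v$ is a finite flat homeomorphism, and $\Phi^*Z_\theta=n_\theta Z_{\theta-1}$ for $\theta\in\Theta_v$ [D2].

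Let $\pi_1,\pi_2:Y_0\to Y$ be the degeneracy maps from Iwahori level at $v$. By [D1], $Y_0$ is flat over $\mathcal O$, $\pi_2^*\omega\cong\pi_1^!\omega$, and $R^i\pi_{1*}\pi_2^*\omega=0$ for $i>0$. Duality gives a trace $\mathrm{st}:\pi_{1*}\pi_2^*\omega\to\omega$. The weight one Hecke operator is $T_v=\mathrm{st}\circ\pi_2^*$. It also acts on sections over the ordinary locus, and the calculation at the cusps in [D3, §6] gives
$$a(y,T_vf)=a(y\varpi_v,f)+a(y/\varpi_v,S_vf)\tag{1}$$
for integral $y$.

The special fibre $\bar Y_0$ is étale locally a product of nodes and a smooth factor. The closure of its ordinary locus is the union of two copies $i,j:\bar Y\to\bar Y_0$ of $\bar Y$. Here $\pi_1i=\pi_2j=\mathrm{id}$ and $\pi_2i=\Phi$, while $\pi_1j$ is $\Phi$ composed with a diamond operator. Each copy meets the other components in the reduced divisor $Z=\sum_{\theta\in\Theta_v}Z_\theta$ [D1]. So for $c=i$ or $j$, adjunction gives
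$$c^*\pi_2^*\omega\cong\big((\pi_1c)^!\omega\big)(Z),\tag{2}$$
and on the corresponding ordinary part $\mathrm{st}$ is the trace of the finite flat map $\pi_1c$.

THEOREM 2. *Let $A$ be finite. Let $f$ be a section of $\omega$ over the ordinary locus of $Y_A$ such that, for every $v|p$, $T_vf=a_vf$ with $a_v\in A$. Then $f$ extends to $Y_A$.*

We use induction on the length of $A$. Take $\eta\ne0$ killed by $\mathfrak m_A$, and suppose that $f\bmod\eta$ extends to a section $f'$ on $Y_{A/\eta}$. On each affine open $W$ lift $f'$ to a regular section $f_W$, and write
$$f=f_W+\eta u_W,$$
where $u_W$ is a section of $\omega$ on the ordinary locus of $\bar W$. The polar part of $u_W$ is independent of choices. Let $m_\theta\ge0$ be the largest order of pole along a component of $Z_\theta$. As $\bar Y$ is smooth, it suffices to show that every $m_\theta$ is zero.

Fix $v$. By the vanishing of higher direct images, $\pi_2^*f'$ lifts to a regular section $s$ of $\pi_2^*\omega\otimes A$ on $\pi_1^{-1}W$. Over the ordinary locus write $\pi_2^*f=s+\eta h$. On $\pi_1^{-1}W\cap\pi_2^{-1}W'$ the regular sections $s$ and $\pi_2^*f_{W'}$ agree modulo $\eta$. By flatness, $h-\pi_2^*u_{W'}$ extends regularly there. Thus $i^*h$ has the polar part of $\Phi^*u$, and $j^*h$ has the polar part of $u$.

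The regular section $a_vf_W-\mathrm{st}(s)$ vanishes modulo $\eta$ on the ordinary locus, hence everywhere. Therefore
$$\bar a_vu_W-\mathrm{st}(i^*h)-\mathrm{st}(j^*h)\quad\text{is regular on }\bar W.\tag{3}$$

Suppose that $m=\max_{\theta\in\Theta_v}m_\theta$ is positive, and take $\theta$ with $m_\theta=m$. Choose a component of $Z_\theta$ with a pole of order $m$. Let $\xi\in Z_{\theta-1}$ be the generic point of its preimage under $\Phi$. By (2), $\mathrm{st}(i^*h)$ has a pole of order exactly $n_\theta m+1$ at $\xi$.

The preimage of $\xi$ under $\pi_1j$ lies on $Z_{\theta-2}$, with ramification index $n_{\theta-1}$. There $j^*h$, viewed in $(\pi_1j)^!\omega$, has a pole of order at most $m_{\theta-2}+1$. The trace is $\mathcal O_{\bar Y}$-linear and preserves regularity. Hence $\mathrm{st}(j^*h)$ has a pole of order at most $\lceil(m_{\theta-2}+1)/n_{\theta-1}\rceil$ at $\xi$. Since $u_W$ has a pole of order at most $m$, (3) gives
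$$n_\theta m+1\le\big\lceil(m_{\theta-2}+1)/n_{\theta-1}\big\rceil .$$
This forces $n_\theta=n_{\theta-1}=1$ and $m_{\theta-2}=m$. Repeating with $\theta-2$ in place of $\theta$, we find that every $n_\theta$ is $1$. This contradiction proves the theorem.

## 2. Ordinary deformation rings

Fix $\bar\rho$ as in Theorem 1, and a non-empty finite set $S$ of primes, none above $p$, outside which $\bar\rho$ is unramified. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$. We enlarge $\mathcal O$ freely. In particular $\mathbb F$ contains all eigenvalues of $\bar\rho$.

Call $k$ *admissible* if $k>2$, $k\equiv1\bmod p-1$, and $\det\bar\rho$ has a characteristic zero lift $\psi$ on $G_S$ taking the value $(-1)^k$ on all complex conjugations. The universal such lift $\psi^{\rm univ}$ takes values in $\Lambda=\mathcal O[C]$, for a finite abelian $p$-group $C$. Put $\nu=\epsilon^{k-1}\psi^{\rm univ}$.

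For $v|p$ put $d_v=[F_v:\mathbb Q_p]$ and choose a character $\bar\chi_v$ occurring in $\bar\rho|_{G_v}$. An *ordinary lift* over a $\Lambda$-algebra is a lift $r$ of $\bar\rho|_{G_v}$ with determinant $\nu$, together with an unramified lift $\chi$ of $\bar\chi_v$, such that for $\chi'=\nu/\chi$
$$\operatorname{tr}r=\chi+\chi',\qquad(r(g)-\chi'(g))(r(h)-\chi(h))=0\quad(g,h\in G_v).\tag{4}$$
Let $R_v$ be the universal ring for such pairs.

LEMMA 1. *If $\bar\rho(\mathrm{Frob}_v)$ is scalar, then $R_v$ is flat over $\Lambda$ and $R_v\otimes_\Lambda\mathbb F$ is Cohen–Macaulay of dimension $3+d_v$. Otherwise $R_v$ has a presentation over $\Lambda$ with $3+d_v+h$ generators and $h$ relations, for some $h$.*

In the second case $r(\mathrm{Frob}_v)-\chi(\mathrm{Frob}_v)$ has a unit entry and determinant zero. Its image is therefore a line, and by (4) $G_v$ acts on it by $\chi'$. So an ordinary lift amounts to a line, the value $\chi(\mathrm{Frob}_v)$, and a cocycle for $\chi'/\chi$. If $h=\dim H^2(G_v,\bar\chi'/\bar\chi)$, the residual cocycles have dimension $1+d_v+h$. Obstruction theory gives the presentation.

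In the first case we twist to make $\bar\rho|_{G_v}$ trivial. The maximal pro-$p$ quotient of $G_v$ has generators $g_0,\dots,g_s$. Either $s=d_v$ and there is no relation, or $s=d_v+1$ and there is one. Let $B$ be the ring parametrising $\chi$ and matrices $r(g_i)$, congruent to $1$, with traces $\chi(g_i)+\chi'(g_i)$. It is a power series ring over $\Lambda$ in $3s+4$ variables. Consider the $2\times(2s+2)$ matrix
$$\mathbf M=\big(r(g_0)-\chi(g_0)\mid\cdots\mid r(g_s)-\chi(g_s)\big).$$
Let $D$ be the quotient of $B$ by its $2\times2$ minors, and put $N=\operatorname{Sym}^2\operatorname{coker}\mathbf M$.

Over $\mathbb F$, the scheme of points of $B$ together with a line containing the image of $\mathbf M$ is regular and connected of dimension $s+3$. It surjects onto $\operatorname{Spec}\bar D$. So $\operatorname{Spec}\bar D$ is irreducible, of the generic codimension $2s+1$. By [E, Theorem A2.10], $D$ and $N$ are then resolved by the Eagon–Northcott and Buchsbaum–Eisenbud complexes of length $2s+1$, also after reduction to $\mathbb F$. Hence both are $\Lambda$-flat, with Cohen–Macaulay fibres of dimension $s+3$.

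The adjugate of $r(g_i)-\chi(g_i)$ is $\chi'(g_i)-r(g_i)$. So over $D$ the free group on the $g_i$ acts by $\chi'$ on the image of $\mathbf M$ and by $\chi$ on its cokernel. Induction on the length of a word gives $\operatorname{tr}r=\chi+\chi'$. If there is no relation, then $R_v=D$ and we are done.

Otherwise let $1+\mathbf Y$ be the value of $r$ on the relation. Then $\operatorname{tr}\mathbf Y=0$ and $\mathbf Y\mathbf M=0$. So $(x,y)\mapsto x\wedge\mathbf Yy$ defines a map $N\to D$, whose cokernel is $R_v$. Take $\chi(\mathrm{Frob}_v)=1+T\in\mathbb F[[T]]$. By local duality the cocycles for $\chi'/\chi$ then have rank $d_v+1<s+1$. Hence $\mathbf Y$ does not vanish at the generic point of $\bar D$. At that point $\bar N$ is free of rank one, so $\bar N\to\bar D$ is bijective there. As $\bar N$ has no embedded primes, the map is injective. Its cokernel is Cohen–Macaulay of dimension $s+2$, and $R_v$ is $\Lambda$-flat. This proves the lemma.

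Let $R^{\rm ord}$ be the universal ring for totally odd deformations $r$ of $\bar\rho$ with determinant $\nu$, unramified outside $S$ and $p$, and equipped with characters $\chi_v$ satisfying (4) at each $v|p$.

THEOREM 3. *The ring $R^{\rm ord}$ is reduced, and is finite and flat over $\mathcal O$. Each characteristic zero point comes from a Hilbert newform of weight $k$ and level prime to $p$, and $\chi_v(\mathrm{Frob}_v)$ is the unit root of its Hecke polynomial at $v$.*

We assume Theorem 4 below, whose proof uses only Lemma 1 from this section. By Carayol's theorem $R^{\rm ord}$ is topologically generated over $\Lambda$ by traces and the $\chi_v(\mathrm{Frob}_v)$. Theorem 4 shows that these are constant at every point over $\mathbb F'[[T]]$, for $\mathbb F'/\mathbb F$ finite. So $R^{\rm ord}/\lambda$ is artinian, and $R^{\rm ord}$ is finite over $\mathcal O$.

Let $\Sigma$ be the set of places above $p$ and $\infty$. At a real place the ring $R_v$ of odd lifts is a completion of $\Lambda[a,b,c]/(a^2+bc-1)$. The version of $R^{\rm ord}$ framed at $\Sigma$ is a power series ring over it in $4|\Sigma|-1$ variables. It also has a presentation
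$$\big(\widehat\bigotimes_{v\in\Sigma}R_v\big)[[x_1,\dots,x_{h+|\Sigma|-1}]]/(f_1,\dots,f_h),$$
the tensor product being over $\Lambda$. This is the obstruction calculation of [K1, §4.1], which is the same over $\Lambda$ as over $\mathcal O$. It uses the surjectivity of the localisation map on $H^2(\operatorname{ad}^0\bar\rho)$ at $\Sigma$, which holds because $S$ is non-empty.

By Lemma 1 the framed ring is therefore the quotient of a Cohen–Macaulay ring of some dimension $4|\Sigma|+h'$ by $h'$ elements. By finiteness its dimension is at most $4|\Sigma|$, so these elements form a regular sequence. Thus $R^{\rm ord}$ is Cohen–Macaulay of dimension one, and hence flat over $\mathcal O$.

A characteristic zero point $r$ is modular by Theorem 4. It is ordinary of weight $k>2$, hence crystalline, and local-global compatibility gives the assertions at $p$. A tangent vector at $r$ is an ordinary, hence semistable, deformation with fixed determinant. It lies in $H^1_f(F,\operatorname{ad}^0r)$, because the local components of a newform are generic. Newton and Thorne [NT, §5] prove that this group vanishes unless the newform has complex multiplication by a subfield of $F(\mu_{p^\infty})$. Our hypothesis on $\bar\rho$ excludes that case. So $R^{\rm ord}[1/p]$ is reduced, and the theorem follows.

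## 3. Patching

THEOREM 4. *Let $A$ be the ring of integers of a local field, and let $r$ be an $A$-valued point of $R^{\rm ord}$. If $A$ has characteristic zero, then $r$ is modular. If $A$ has characteristic $p$, then $r$ has finite image.*

We may suppose that $A=\mathcal O$ or $\mathbb F[[T]]$, and we specialise $\nu$ to an $\mathcal O$-valued character inducing $\det r$. By solvable descent we may replace $F$ by solvable totally real extensions. We choose these with prescribed local behaviour, and disjoint from the field cut out by $\bar\rho$ and $\epsilon$.

*Base change.* Let $\Sigma_0$ be the set of primes not above $p$ at which $r$ is infinitely ramified. It is empty in characteristic $p$. We claim that we can arrange the following, where now $\Sigma=\Sigma_0\cup\{v|p\infty\}$.

- The integers $[F:\mathbb Q]$ and $|\Sigma_0|$ are even, and $\bar\rho$ is trivial at the finite places of $\Sigma$.
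- There is an ordinary cuspidal $\pi$ of weight $k$ with $\bar r_\pi=\bar\rho$ and $\det r_\pi=\nu$. It is unramified outside $\Sigma_0$, and $r$ is unramified outside $\Sigma$.
- At $v\in\Sigma_0$, both $r$ and $r_\pi$ are non-split extensions of $\chi_v$ by $\epsilon\chi_v$, for the same unramified $\chi_v$.

Start with a nearly ordinary lift of weight two. Arrange that it has Iwahori level away from $p$, and that $\bar\rho$ is trivial and $\mathbf Nv\equiv1\bmod p^2$ at all bad primes $v\nmid p$. We work on definite quaternion algebras, with level at $p$ deep enough to remove isotropy. As in [SW], replace the trivial character of each Iwahori subgroup by a character of $a/d$ of order $p^2$. This gives a congruent form which is principal series at the bad primes, and so is unramified away from $p$ after base change.

Next raise the level at the primes $v\in\Sigma_0$ one at a time, by Ribet's argument. Before each step make a quadratic extension which splits the primes already treated and is inert at the others. Then use the algebra ramified at the primes already treated. By Ihara's lemma and its dual, the absence of $v$-new forms would make $T_v^2-(\mathbf Nv+1)^2S_v$ a unit in the local Hecke algebra, which it is not.

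After base change the form is ordinary. Move in its Hida family to weight $k$, which preserves the conductor away from $p$. The quotient of the two determinants is a totally even character of $p$-power order. Once it is made unramified it is a square, so we remove it by twisting. A last base change removes the ramification of the twist and matches the characters $\chi_v$. This proves the claim.

For $v\in\Sigma_0$ let $R_v$ be the reduced flat quotient of the lifting ring whose characteristic zero points are the extensions of $\chi_v$ by $\epsilon\chi_v$. For $v|p\infty$ use the rings of Section 2, which are flat by Lemma 1. At finite places the generic fibre parametrises a line, a character $\chi$ (fixed if $v\in\Sigma_0$) and a cocycle. It is smooth, since at $p$ the relevant $H^2$ vanishes for $k>2$. Scaling the cocycle shows that it is geometrically connected. At real places the same two properties are standard [KW]. So $R^{\rm loc}=\widehat\bigotimes_{v\in\Sigma}R_v$ is a domain of dimension $1+3|\Sigma|$, with smooth generic fibre.

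*Auxiliary primes.* For odd $p$ put $\mathfrak g=\operatorname{ad}^0\bar\rho$ and $F_\infty=F(\mu_{p^\infty})$. For $p=2$ put $\mathfrak g=\operatorname{ad}\bar\rho$. In that case let $\zeta$ be a root of unity of largest $2$-power order with $\zeta+\zeta^{-1}\in F$, and put $y_0=2+\zeta+\zeta^{-1}$. Let $F_\infty$ be obtained from $F(\mu_{2^\infty})$ by adjoining all $2$-power roots of $y_0$. The element $\sqrt{y_0}$ lies in $F(\mu_{2^\infty})$ but not in $F$. Taking commutators with complex conjugation shows that $\mathrm{Gal}(F_\infty/F)^{\rm ab}=\mathrm{Gal}(F(\mu_{2^\infty})/F)\cong\{\pm1\}\times\mathbb Z_2$. In both cases $\bar\rho$ is absolutely irreducible on $H=G_{F_\infty}$.

Let $\xi$ be a cocycle for $\mathfrak g(1)$. Suppose that $\xi(\sigma)\in(\sigma-1)\mathfrak g$ for every $\sigma\in H$ with $\bar\rho(\sigma)$ non-scalar. For these $\sigma$ we have $\operatorname{tr}\xi(\sigma)=\operatorname{tr}(\xi(\sigma)\bar\rho(\sigma))=0$. They generate $H$, so $\operatorname{tr}\xi=0$ on $H$, and the second equality holds for scalar $\bar\rho(\sigma)$ too. The first order deformation of $\bar\rho|_H$ defined by $\xi$ thus has constant trace, and is trivial by Carayol's theorem. So $\xi$ comes from $H^1(F_\infty/F,\mathfrak g^H(1))$. This group has dimension $0$ for odd $p$, and $2$ for $p=2$.

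We can therefore choose $\sigma_1,\dots,\sigma_q\in H$, with $q\ge|\Sigma|$ and each $\bar\rho(\sigma_i)$ non-scalar, which detect all other classes unramified outside $\Sigma$. We may assume that each $r_\pi(\sigma_i)$ has distinct eigenvalues. If $\pi$ is dihedral, this holds because $r_\pi(\sigma_i)$ is semisimple. Otherwise the image of every open subgroup of $H$ has Zariski closure containing $\mathrm{SL}_2$, and we perturb $\sigma_i$. Choose sets $Q_n$ of $q$ primes $w$ whose Frobenius lifts $\phi_w$ tend to the $\sigma_i$ in the Galois group of the maximal extension unramified outside $\Sigma$.

For odd $p$ put $t=0$ and $G_n=1$. For $p=2$ put $t=q+2-|\Sigma|$. The $\Sigma$-units have rank $|\Sigma|-1$, and $-1$ and $y_0$ are arbitrarily high $2$-power powers at $Q_n$ as $n\to\infty$. So by class field theory, after passing to a subsequence, $G_F$ has a quotient $G_n\cong(\mathbb Z/2^n)^t$ which is unramified outside $Q_n$ and split at $\Sigma$.

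Let $R_n$ be the ring of deformations unramified outside $\Sigma\cup Q_n$ and of type $R_v$ at each $v\in\Sigma$. We fix the global determinant only when $p$ is odd. Its framed version is $R_n^\square=R_n[[z_1,\dots,z_{4|\Sigma|-1}]]$. At $w\in Q_n$, $H^0(G_w,\mathfrak g)$ has dimension $1$ for odd $p$ and $2$ for $p=2$, since $\bar\rho(\phi_w)$ is non-scalar. The Greenberg–Wiles formula shows that $R_n^\square$ needs $q+|\Sigma|-1$ generators over $R^{\rm loc}$ for odd $p$, and $2q+1$ for $p=2$. In both cases it is a quotient of
$$P=R^{\rm loc}[[x_1,\dots,x_{q+t+|\Sigma|-1}]],\qquad \dim P[1/p]=N:=q+t+4|\Sigma|-1 .$$

*Hecke algebras.* Use the definite quaternion algebra ramified at $\Sigma_0$. Consider forms over $\mathcal O$ of weight $k$, with the central character of $\pi$. We require them to transform like $\pi$ under the full local groups at $\Sigma_0$, and to have Iwahori level at $p$. At $Q_n$ take the kernel of the map $a/d$ from the Iwahori subgroups onto $\Delta_n=(\mathbb Z/p^n)^q$. The isotropy groups have exponent bounded in terms of $F$. So, after passing to a subsequence, they map trivially to $\Delta_n$.

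Let $M_n$ be the ordinary part belonging to $\bar\rho$. It is free over $\mathcal O[\Delta_n]$, and its coinvariants are the corresponding forms with Iwahori level at $Q_n$. Let $\mathbb T_n$ be generated by $\Delta_n$, the good Hecke operators, and the operators $U_v$ and $U_w$ for $v|p$ and $w\in Q_n$. It carries a deformation $r_n$ of $\bar\rho$.

Let $\delta_w\in\Delta_n$ correspond to a generator $\tau_w$ of tame inertia at $w$. Local-global compatibility shows that $U_w$ is a root of the characteristic polynomial of $r_n(\phi_w)$. If $U_w'$ is the other root, then
$$(r_n(\phi_w)-U'_w)(r_n(\tau_w)-\delta_w)=0.\tag{5}$$
Indeed, this is immediate for principal series and special representations, and for twists of unramified representations the second factor is zero. The first factor has a unit entry at every maximal ideal, so (5) determines $\delta_w$.

Twisting $r_n$ by the tautological character $[\,\cdot\,]$ of $G_n$ gives a map $R_n\to\mathbb T_n[G_n]$. Put $B_n=\mathbb T_n[G_n]\mathbin{\widehat\otimes}_{R_n}R_n^\square$. By (5), $B_n$ is generated over $P$ by generators $\kappa_1,\dots,\kappa_t$ of $G_n$ and the elements $X_w=U_w[\phi_w]$. Each $\kappa_i^2$ is a value of $\det/\nu$. Each $X_w$ is a root of the characteristic polynomial of $\phi_w$ in the universal deformation.

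Thus the $B_n$ are quotients of one complete semilocal noetherian ring. Pass to a subsequence along which the defining ideals, and lifts of the finitely many elements we consider, are eventually constant modulo each power of its radical. The limit $B_\infty$ is a quotient of the finite flat $P$-algebra
$$\tilde P=P[\kappa_i,X_w]/(\text{the limiting quadratic equations}).$$

*The limit.* We claim that $B_\infty=\tilde P$. The form $\pi$ gives a point $x_0$ of $P[1/p]$, above which $\tilde P$ is étale. So $\tilde P$ is reduced, and is smooth at the points above $x_0$. Every component of $\tilde P$ contains one of these points. It is therefore enough to show that $B_\infty[1/p]$ has dimension at least $N$ at each of them.

Twisting by quadratic characters of $G_n$ gives $R_n$-automorphisms of $\mathbb T_n[G_n]$ which change the signs of the $\kappa_i$ at will. So we may assume that all $\kappa_i=1$. Our point $\mathfrak p$ is then the limit of points $\mathfrak p_n$ of $B_n$ given by $\pi$, with $z_j=0$ and $U_w=\alpha_w$ an eigenvalue of $r_\pi(\phi_w)$. Let $\beta_w$ be the other eigenvalue.

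Let $y_1,\dots,y_N$ be the elements $\delta_w-1$, $\kappa_i-1$ and $z_j$, and let $\mathfrak a$ be the ideal they generate. Put $M'_n=M_n[G_n][[z]]$. Choose a fixed Hecke operator $e$ which is non-zero on $\pi$ and kills the finitely many other automorphic representations occurring when $Q_n$ is omitted. Put
$$e_n=e\prod_{w\in Q_n}\big(\mathbf Nw\,U_w^2-\nu(\phi_w)\big)(U_w-\beta_w).$$
The first factor at $w$ kills the $w$-new forms. Hence $\mathfrak p_ne_nM'_n\subset\mathfrak aM'_n$. The value $c_n$ of $e_n$ at $\mathfrak p_n$ has bounded valuation, because $\mathbf Nw\to1$ and $r_\pi(\sigma_i)$ has distinct eigenvalues.

Suppose that $\Psi(y)\in\mathfrak p^{j+1}B_\infty$, where $\Psi$ is homogeneous of degree $j$ over $\mathcal O$. For any $M$ and all large $n$, we have $\Psi(y)\in\mathfrak p_n^{j+1}+p^MB_n$. Therefore
$$\Psi(y)e_n^{j+1}M_n'\subset(\mathfrak a^{j+1},p^M)M_n' .$$
For large $n$, the module $M'_n/(\mathfrak a^{j+1},p^M)$ is free over $\mathcal O[y]/(\mathfrak a^{j+1},p^M)$. Apply the inclusion to a lift of a primitive $\mathfrak p_n$-eigenvector in $M'_n/\mathfrak a$. We obtain $c_n^{j+1}\Psi\equiv0\bmod p^M$. As $M$ is arbitrary, $\Psi=0$. So the graded ring of $B_\infty[1/p]$ at $\mathfrak p$ contains a polynomial ring in $N$ variables. This proves the claim.

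*Removing $Q_n$.* Fix $j$ and put $A_j=A/\mathfrak m_A^j$. For each $n$, $r$ gives a map $P\to R_n^\square\to A_j$, which we may take independent of $n$ along a subsequence. It extends to $\tilde P=B_\infty$ by sending $\kappa_i$ to $1$ and adjoining the $X_w$. For some large $n$ we obtain a homomorphism
$$\mathbb T_n\longrightarrow A_j[X_w:w\in Q_n]\big/\big(X_w^2-\operatorname{tr}r(\phi_w)X_w+\det r(\phi_w)\big).$$
It takes $r_n$ to $r$ and $U_w$ to $X_w$. By (5) it is trivial on $\Delta_n$.

By Jacquet–Langlands and the duality between cusp forms and Hecke algebras, there is a classical form with coefficients in $\mathbb T_n$ whose $y$th coefficient is the Hecke operator $T(y)$. Put $b_{w,i}=\operatorname{tr}\operatorname{Sym}^ir(\phi_w)$ and $b_{w,-1}=0$. The rules
$$\prod X_w^{i_w}\mapsto\prod b_{w,i_w},\qquad\prod X_w^{i_w}\mapsto\prod b_{w,i_w-1}$$
define $A_j$-linear functionals on the ring above. By (a) they give forms $f,f'\in\mathcal V_k(A_j)$. Both are invariant under the Iwahori subgroups at $Q_n$.

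Comparing Fourier coefficients, $f$ is a unit multiple of $\operatorname{diag}(\prod\varpi_w,1)f'$. So $f$ is also invariant under the opposite Iwahori subgroups, and hence under every $\mathrm{GL}_2(\mathcal O_{F,w})$. Thus $f$ is a normalised ordinary eigenform attached to $r\bmod\mathfrak m_A^j$, of tame level independent of $j$.

By (c), $r$ is a point of the weight $k$ quotient of Hida's Hecke algebra. In characteristic zero it is therefore modular. In characteristic $p$ its traces lie in $\mathbb F$, so it has finite image. This completes the proofs of Theorems 4 and 3.

## 4. Weight one forms

We can now assemble the pieces. Keep $\bar\rho$ and $S$ as in Section 2. Put $\mathfrak n=\prod_{v\in S}v^{2+\mathrm{sw}_v(\bar\rho)}$, where $\mathrm{sw}_v$ is the Swan conductor. Let $R_S$ be the universal ring for totally odd deformations of $\bar\rho$ to $G_S$.

Consider the Katz cusp forms of weight one and level $U_1(\mathfrak n)$, with coefficients in $L/\mathcal O$, which are killed by $U_v$ for $v\in S$. Let $\mathcal S$ be their localisation at the maximal ideal attached to $\bar\rho$. Let $\mathbb T_S$ be the $\mathcal O$-algebra generated by the $T_v$ and $S_v$, for $v\notin S$, acting on $\mathcal S$.

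THEOREM 5. *There is an isomorphism $R_S\cong\mathbb T_S$ taking the trace and determinant of $\mathrm{Frob}_v$ to $T_v$ and $S_v$ for all $v\notin S$. The Pontryagin dual of $\mathcal S$ is free of rank one over $R_S$.*

Let $A$ be a finite quotient of $R_S$, with representation $\rho$, and let $p^M$ be its characteristic. There is an admissible $k\equiv1\bmod(p-1)p^{M-1}$. For odd $p$ this is clear. For $p=2$ an odd $k$ will do unless $\det\bar\rho$ has no totally odd lift on $G_S$ in characteristic zero. In that case an odd number of complex conjugations multiply to $1$ in the $2$-part of $G_S^{\rm ab}$. Then $-1=1$ in $A$, so $M=1$ and an even $k$ will do.

Let $R$ be the product of the rings $R^{\rm ord}$ over all choices of the $\bar\chi_v$. Put
$$\tilde A=A[X_v:v|p]\big/\big(X_v^2-\operatorname{tr}\rho(\mathrm{Frob}_v)X_v+\det\rho(\mathrm{Frob}_v)\big).$$
We have $\epsilon^{k-1}=1$ in $A$. By the Cayley–Hamilton theorem, $\rho$ and the unramified characters $\mathrm{Frob}_v\mapsto X_v$ satisfy (4). So we get a homomorphism $R\to\tilde A$.

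Define multiplicative coefficients in $R$ as follows. For $i>0$, the coefficient at $v^i$ is $0$ if $v\in S$, is $\chi_v(\mathrm{Frob}_v)^i$ if $v|p$, and is $\operatorname{tr}\operatorname{Sym}^ir(\mathrm{Frob}_v)$ otherwise. By Theorem 3, at each characteristic zero point these are the coefficients of a newform, stabilised at $p$ and with its Euler factors at $S$ removed. That form has level $U_1(\mathfrak n)\cap U_0(p)$, because the Swan conductor depends only on $\bar\rho$. Since $R$ is reduced, finite and flat, we obtain a classical form with coefficients in $R$.

Compose $R\to\tilde A$ with the $A$-linear functional
$$\prod X_v^{i_v}\longmapsto\prod\operatorname{tr}\operatorname{Sym}^{i_v}\rho(\mathrm{Frob}_v).$$
By (a) and (b) we get a normalised $f\in\mathcal V_1(A)$ of level $\mathfrak n$, with central character $\det\rho$. Its coefficient at $v^i$ is $\operatorname{tr}\operatorname{Sym}^i\rho(\mathrm{Frob}_v)$ for every $v\notin S$. By (1), $T_vf=\operatorname{tr}\rho(\mathrm{Frob}_v)f$ also for $v|p$. Theorem 2 now shows that $f$ is a Katz cusp form over $A$. Its eigenvalues give a homomorphism $\mathbb T_S\to A$.

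In the other direction, [DDW] shows that the cuspidal weight one Hecke algebra modulo $p^M$ carries a two-dimensional pseudo-representation which is unramified at all $v\nmid\mathfrak n$, including $v|p$, with $\mathrm{Frob}_v\mapsto(T_v,S_v)$. (If $\mathfrak n$ is not small, apply this at two coprime auxiliary levels.) It is totally odd by (c). Since $\bar\rho$ is absolutely irreducible, we get a surjection $R_S\to\mathbb T_S$. Its composite with $\mathbb T_S\to A$ is the quotient map, for every $A$. Hence it is an isomorphism. Finally the pairing $(T,f)\mapsto a(1,Tf)$ between $\mathbb T_S$ and $\mathcal S$ is perfect, by the $q$-expansion principle. This proves the theorem.

To deduce Theorem 1, choose $S$ containing the ramified primes of $\rho$. The ring $R_S\cong\mathbb T_S$ is finite over $\mathcal O$. By the theorem on formal functions, the forms constructed above give a Katz cusp form over $R_S$. We push it forward to $A$. Any enlargement of $\mathcal O$ can be undone by the $q$-expansion principle.

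The torsion-free quotient of $R_S$ acts faithfully on classical weight one forms, so it is reduced. The representations attached to these forms have finite image, by work of Deligne–Serre, Rogawski–Tunnell, Ohta and Wiles. The torsion ideal of $R_S$ is finite. So the universal deformation, and with it $\rho$, has finite image.

COROLLARY 1. *Let $p$ be any prime. Let $\rho:G_{\mathbb Q}\to\mathrm{GL}_2(A)$ be continuous, odd, finitely ramified and unramified at $p$, with $\bar\rho$ absolutely irreducible. Then $\rho$ comes from a Katz cusp form of weight one over $A$.*

Indeed, by Serre's conjecture ([KW], [K2]), $\bar\rho$ arises in weight $p$ and level prime to $p$. The form is ordinary, since otherwise $\bar\rho|_{G_p}$ would be irreducible by a theorem of Fontaine. Its Hida family contains a form of weight two, so Theorem 1 applies.

Serre asked when a weight one form in characteristic $p$ lifts to characteristic zero (see [BT]). The lifting forms make up the maximal divisible submodule of $\mathcal S$. So Theorem 5 measures the failure to lift exactly, for all powers of $p$ at once.

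COROLLARY 2. *The quotient of $\mathcal S$ by the forms coming from classical weight one forms killed by the $U_v$, $v\in S$, is Pontryagin dual to $R_S[p^\infty]$. In particular every form in $\mathcal S$ arises in this way if and only if $R_S$ is flat over $\mathcal O$.*
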